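\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\na}{\nabla}
\newcommand{\1}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{assu}{Assumption}
\newtheorem{exemple}{Example}
\newtheorem{rem}{Remark}

\title{The Batchelor scale for generic Markov-modulated flows at high frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
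A passive scalar with diffusivity $\kappa$ is stirred on the torus by a combination of finitely many incompressible vector fields, with coefficients resampled at rate $\varepsilon^{-1}$. The Batchelor scale conjecture predicts that its Lyapunov exponent remains bounded as $\kappa$ vanishes. We prove this, for every small fixed $\varepsilon$, under an explicit condition on the Poisson brackets of the complexified fields. With sufficiently many fields (twelve in the plane), the condition is open and dense among entire vector fields. Generically, the exponent lies almost surely between $-C\varepsilon$ and $-c\varepsilon$, for every initial condition and every small $\kappa$. The flows have a positive correlation time and need not have any spatial symmetry. The main idea is that the logarithm of an exponentially weighted Fourier norm is subharmonic in the real coefficients of the flow, up to a bounded error.
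\end{abstract}

\section{Introduction}

Let $F_1,\dots,F_N$ be smooth divergence-free vector fields on $\T^d=\R^d/2\pi\Z^d$, $d\geqslant2$, and set $F_\xi=\sum_i\xi_iF_i$. Let $\sigma$ be the stationary Markov process with generator $Qf=\pi f-f$, where $\pi$ is the uniform law on the unit ball of $\R^N$. A diffusing substance carried by the Markov-modulated ODE $x'=F_{\sigma(t/\varepsilon)}(x)$ obeys
\begin{equation}\label{eq:pde}
\partial_t\rho+F_{\sigma(t/\varepsilon)}\cdot\na\rho=\kappa\Delta\rho\,.
\end{equation}
We take a deterministic $\rho(0)=\rho_0\neq0$ in the space $L^2_0$ of real mean-zero square-integrable functions. We study the Lyapunov exponent
\begin{equation}\label{eq:lambda}
\lambda_{\varepsilon,\kappa}=\lim_{t\to\infty}\frac1t\ln\|\rho(t)\|
=-\lim_{t\to\infty}\frac\kappa t\int_0^t\frac{\|\na\rho(s)\|^2}{\|\rho(s)\|^2}\,\dd s\,,
\end{equation}
where $\|\cdot\|$ is the $L^2$ norm. Between jumps of $\sigma$, the solution operators are i.i.d.\ compact contractions. Hence the limit exists almost surely in $[-\infty,0]$, by \cite[Corollary 2.2]{Ruelle}.

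For Markov-modulated cooperative matrices, Monmarch\'e and Strickler \cite{MS} expanded the top Lyapunov exponent in powers of $\varepsilon$ around the principal eigenvalue of the averaged matrix. Their argument uses a compact simplex on which the averaged flow has a global attractor. For \eqref{eq:pde}, positivity is of no help on $L^2_0$, the projective space is not compact, and the spectral gaps of the averaged operator $\kappa\Delta$ close as $\kappa\to0$. We show that, for generic fields, the exponent is nevertheless of the size of a first-order correction:
\begin{equation}\label{eq:goal}
-C\varepsilon\leqslant\lambda_{\varepsilon,\kappa}\leqslant-c\varepsilon
\qquad\text{for $\varepsilon$ small and fixed, and all small $\kappa>0$.}
\end{equation}
By \eqref{eq:lambda}, this says that the scalar settles at a length scale of order $\sqrt\kappa$.

This scale goes back to Batchelor \cite{Batchelor}, and was observed numerically by Miles and Doering \cite{MD}. Upper bounds on the exponent which are uniform in $\kappa$ are known for several random flows \cite{BBPS,CIS}. The uniform \emph{lower} bound is the Batchelor scale conjecture, in the form stated in \cite[Section 1.2]{HPRY}. Even finiteness is delicate, since solutions may decay faster than exponentially \cite{Rowan1}. An and Xu \cite{AX} excluded this at fixed diffusivity for rapidly oscillating periodic flows. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} obtained the lower bound $-C\kappa^{-q}$, $q>3$, for Navier--Stokes flows with noise on all modes. A uniform bound was proved by Chemnitz and Chemnitz \cite{CC} for a white-in-time flow with four modes, and by Stacy \cite{Stacy} for any finite set of white-in-time Fourier modes on $\T^2$. These last two proofs combine It\^o's formula with the algebra of a translation-invariant noise. To our knowledge, the conjecture has not been established in the literature for an exponentially mixing flow with positive correlation time, nor for an open set of flows.

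Our proof follows the norm $\|e^{-a\sqrt{1-\Delta}}\rho\|$. Stirring tends to decrease its logarithm by an amount proportional to the dominant frequency. On the other hand, non-commuting fields force a gain of the same order, by the uncertainty principle. Assumption~\ref{assu:H} below says that the gain wins. This step borrows the logarithmic convexity method of Agmon and Nirenberg \cite{AN} and the mechanism of Melin's inequality \cite{Melin}. It works up to frequencies of order $\varepsilon/\kappa$. Excursions beyond this level are rare, and we bound their cost by making the amplitudes and the holding times complex. Complex analysis in the noise was used in a different way by Rowan \cite{Rowan2}, who applied Jensen's formula to a dynamo with random phases.

Section~\ref{sec:main} contains Theorem~\ref{thm:main}, which gives \eqref{eq:goal} under two assumptions on the fields. Section~\ref{sec:appli} shows that they are generic (Theorem~\ref{thm:generic}). Three intermediate propositions are proved in the Annex.

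\bigskip

We now state the assumptions. Suppose that the $F_i$ extend holomorphically to a neighbourhood of the tube $\{x+\ii y: x\in\T^d,\ |y|\leqslant a\}$. For $x\in\T^d$ and $k\in\R^d\setminus\{0\}$, put
\[
p_i(x,k)=k\cdot F_i\Big(x+\ii a\frac k{|k|}\Big),\qquad \Omega_{ij}=\{\im p_i,\im p_j\}\,,
\]
where $\{f,g\}=\na_kf\cdot\na_xg-\na_xf\cdot\na_kg$. Writing $\|\Omega\|_1$ for the sum of the singular values of the matrix $\Omega$, let
\[
q_a^F=\|\Omega\|_1+\sum_{i=1}^N\{\re p_i,\im p_i\}\,.
\]

\begin{assu}\label{assu:H}
For some $a>0$, the fields have such an extension, and $q_a^F(x,k)>0$ for all $x\in\T^d$ and $|k|=1$.
\end{assu}

The second assumption serves only for the upper bound in \eqref{eq:goal}.

\begin{assu}\label{assu:E}
For every $x\in\T^d$, the map $\xi\mapsto(F_\xi(x),\na F_\xi(x))$ is onto $\R^d\times\mathfrak{sl}_d(\R)$.
\end{assu}

\begin{exemple}\label{ex}
Let $d=2$. Let $Y_1,\dots,Y_{12}$ be the shears $l^\perp\cos(nl\cdot x)$ and $l^\perp\sin(nl\cdot x)$, where $\pm l$ runs over the six pairs of integer vectors of length $5$ and $n\geqslant1$ is a fixed integer. Let $G_1,\dots,G_{12}$ be \emph{any} divergence-free trigonometric polynomials with wave numbers smaller than $5n/3$. We shall see in Section~\ref{sec:generic} that $F_i=G_i+\delta Y_i$ satisfies Assumption~\ref{assu:H} for every $\delta\neq0$.
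\end{exemple}

Throughout, we write
\[
X_z=-F_z\cdot\na\,,\qquad U_z=e^{X_z}\,,\qquad P(z,h)=e^{X_z+h\Delta}\,.
\]
For real $z$, the operator $U_z$ is unitary. The successive values of $\sigma(t/\varepsilon)$ are $\xi_1,\xi_2,\dots$, its holding times are $\tau_1,\tau_2,\dots$, and $t_j=\tau_1+\dots+\tau_j$. Thus $\rho(t_j)=P(\tau_j\xi_j,\kappa\tau_j)\rho(t_{j-1})$. Unless stated otherwise, the constants $c,C>0$ and the meaning of ``small'' depend only on $F$ and $a$, while $C_\varepsilon$ may also depend on $\varepsilon$. None of them depends on $\kappa$ or $\rho_0$.

\section{High-frequency bounds}\label{sec:main}

Let $\Lambda=\sqrt{1-\Delta}$ and $W_b=e^{-b\Lambda}$. For $\psi\neq0$ in $L^2$ and $b\geqslant 0$, define
\[
V_b(\psi)=\ln\|W_b\psi\|\,,\qquad n_b(\psi)=\frac{\av{\Lambda W_b\psi,W_b\psi}}{\|W_b\psi\|^2}\,,\qquad R_b(\psi)=\ln\|\psi\|-V_b(\psi)\,.
\]
We write $R=R_a$, with $a$ as in Assumption~\ref{assu:H}. The function $b\mapsto V_b$ is convex, with derivative $-n_b\leqslant-1$. Hence, for $\beta$ of either sign,
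\begin{equation}\label{eq:convex}
V_{b+\beta}\geqslant V_b-\beta n_b\,,\qquad b\leqslant bn_b\leqslant R_b\leqslant bn_0\,.
\end{equation}
Let $D(\psi)=\kappa\|\na\psi\|^2/\|\psi\|^2$. On $L^2_0$, \eqref{eq:convex} gives $\kappa R^2\leqslant2a^2D$. Along \eqref{eq:pde} we have the classical relations
\begin{equation}\label{eq:D}
\frac{\dd}{\dd t}\ln\|\rho\|=-D\,,\qquad\frac{\dd D}{\dd t}\leqslant AD\,,\qquad A=2\max_{|\xi|\leqslant1}\|\na F_\xi\|_\infty\,.
\end{equation}
Indeed, when $\|\rho\|=1$, diffusion contributes $-2\kappa^2(\|\Delta\rho\|^2-\|\na\rho\|^4)\leqslant0$ to $\dd D/\dd t$. In particular $\rho(t)$ is never zero.

The complexified flows exist only for short times, so we cut long holding times into pieces. Fix $T\geqslant1$. The \emph{skeleton chain} has states $(\psi,*)$, meaning that $\sigma$ is about to be resampled, and $(\psi,\xi)$, meaning that it keeps the value $\xi$. To make a step, draw $\xi\sim\pi$ if the label is $*$, draw a standard exponential variable $s$, and solve \eqref{eq:pde} with the field $F_\xi$ for a time $\varepsilon(s\wedge T)$. The new label is $*$ if $s\leqslant T$, and $\xi$ otherwise. By the memoryless property, this chain samples the solution of \eqref{eq:pde}, and the labels $*$ mark the times $t_j$.

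Let $(\psi_i)$ be either the skeleton chain or the sequence $(\rho(t_i))$, and let $\varepsilon$ be small. By \eqref{eq:D}, a step shorter than $\varepsilon/4$ at most doubles $D$, and such a step has probability at most $1/4$. A longer step decreases $\ln\|\rho\|$ by at least $\varepsilon/8$ times the final value of $D$. Thus
$\E D(\psi_i)\leqslant\frac12\E D(\psi_{i-1})+\frac8\varepsilon\E\ln(\|\psi_{i-1}\|/\|\psi_i\|)$, and
\begin{equation}\label{eq:sumD}
\sum_{i=1}^j\E D(\psi_i)\leqslant D(\psi_0)+\frac{16}\varepsilon\,\E\ln\frac{\|\psi_0\|}{\|\psi_j\|}\,.
\end{equation}
All these terms are finite if $\psi_0\in H^1$.

Given $\Gamma>0$, attach to each state a pair $(b,\phi)$, namely $(a,\psi)$ for the state $(\psi,*)$ and $(a+\Gamma\varepsilon^2,U_{\varepsilon\xi}\psi)$ for the state $(\psi,\xi)$. Set
\[
\cV=V_b(\phi)\,,\qquad\mathfrak n=n_b(\phi)\,,\qquad\cR=R_b(\phi)=\ln\|\psi\|-\cV\,.
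\]
The factor $U_{\varepsilon\xi}$ is a corrector: it anticipates the mean remaining displacement. The first proposition says that $\cV$ is almost a submartingale as long as $\cR$ is not too large.

\begin{prop}\label{prop:calm}
Under Assumption~\ref{assu:H}, there exist $T\geqslant 1$ and $\Gamma,\mu,\delta_*>0$ such that the following holds for small $\varepsilon$ and all $\kappa>0$. Every state satisfies $R(\psi)/2\leqslant\cR\leqslant2R(\psi)$. Moreover, from a state with
\[
\cR\leqslant R_*:=\delta_*\varepsilon/\kappa\,,
\]
the decrement $x=\cV-\cV'$ over one step satisfies
\[
x\leqslant C\varepsilon\,\mathfrak n\quad\text{almost surely}\,,\qquad\E x\leqslant\varepsilon^2(C-\mu\,\mathfrak n)\,.
\]
\end{prop}

The second one bounds the cost of coming back to this region.

\begin{prop}\label{prop:return}
Under Assumption~\ref{assu:H}, let $\varepsilon$ be small and let $\kappa$ be small enough in terms of $\varepsilon$. Then $\nu=\inf\{j\geqslant0:R(\rho(t_j))\leqslant R_*/2\}$ is almost surely finite, and
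\[
\E\ln\frac{\|\rho_0\|}{\|\rho(t_\nu)\|}\leqslant C_\varepsilon\big(\kappa R(\rho_0)^2+\kappa^{-1}\big)\,.
\]
\end{prop}

The third one concerns the two-point motion.

\begin{prop}\label{prop:gap}
Under Assumption~\ref{assu:E}, for small $\varepsilon$ and all $\kappa>0$, the operator $\mathcal M=\E\big[P(\tau_1\xi_1,\kappa\tau_1)^{\otimes2}\big]$ has norm at most $1-c\varepsilon^2$ on $L^2_0\otimes L^2_0$.
\end{prop}

\begin{thm}\label{thm:main}
Under Assumption~\ref{assu:H}, there exist $C,\varepsilon_0>0$ with the following property. For each $\varepsilon\in(0,\varepsilon_0]$ there is $\kappa_0>0$ such that, for all $\kappa\in(0,\kappa_0]$ and all $\rho_0\in L^2_0\setminus\{0\}$,
\[
\lambda_{\varepsilon,\kappa}\geqslant-C\varepsilon\qquad\text{almost surely.}
\]
If Assumption~\ref{assu:E} also holds, then in addition $\lambda_{\varepsilon,\kappa}\leqslant-c\varepsilon$ almost surely.
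\end{thm}

\begin{proof}
By the Markov property at time $t_1$, we may take $\rho_0$ smooth. Write $D_0=D(\rho_0)$. We split the trajectory of the skeleton chain into alternating \emph{excursions} and \emph{regular periods}, beginning with a possibly empty excursion. An excursion ends at the first state with label $*$ and $\cR\leqslant R_*/2$. A regular period ends at the first state with $\cR>R_*$. Let $J_j$ be the number of regular periods completed by step $j$, and let $\mathcal L_j=\E\ln(\|\psi_0\|/\|\psi_j\|)<\infty$.

The $L^2$ norm decreases and $\mathfrak n\leqslant\cR/a$. So, for small $\varepsilon$, every regular step satisfies
\begin{equation}\label{eq:Rstep}
0\leqslant\cR'\leqslant\cR+x\leqslant2\cR\,,\qquad\ln\frac{\|\psi\|}{\|\psi'\|}=x+\cR-\cR'\,.
\end{equation}

\textbf{Step 1.} We check that each excursion after the initial one decreases $\ln\|\rho\|$ by at most $C_\varepsilon/\kappa$ in conditional expectation. If it starts with label $*$, then $R\leqslant2R_*$ by \eqref{eq:Rstep}, and Proposition~\ref{prop:return} applies. Otherwise the preceding step lasted $\varepsilon T$ and decreased $\ln\|\rho\|$ by at most $2R_*$. By \eqref{eq:D}, the excursion then starts with $D\leqslant C_\varepsilon/\kappa$. Again by \eqref{eq:D}, the decrease until the next jump and the value of $\kappa R^2$ at that jump both have expectation at most $C_\varepsilon/\kappa$. We apply Proposition~\ref{prop:return} from there.

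\textbf{Step 2.} We show that excursions are rare. For $|y|\leqslant1$ and $0<p\leqslant1$,
\[
(1+y)^{1+p}\leqslant(1+y)(1+py)\leqslant1+y+2py_+\,.
\]
Take $y=x/\cR$ and $p=c\varepsilon$, with $c$ so small that Proposition~\ref{prop:calm} gives $\E(x+2px_+)\leqslant C$. In a regular step we obtain
\[
\E(\cR')^{1+p}-\cR^{1+p}\leqslant C\cR^p\leqslant C\kappa^{-p/2}(1+\kappa\cR^2)\leqslant C\kappa^{-p/2}(1+D)\,.
\]
Each completed regular period increases $\cR^{1+p}$ by at least $R_*^{1+p}/2$. An unfinished one decreases it by at most the same amount. Summing over the regular steps and using \eqref{eq:sumD} yields
\begin{equation}\label{eq:J}
\E J_j\leqslant1+C_\varepsilon\kappa^{1+p/2}(j+D_0+\mathcal L_j)\,.
\end{equation}

\textbf{Step 3.} Sum the identity in \eqref{eq:Rstep} over a regular period. The terms $\cR-\cR'$ add up to a negative number if the period is completed, and to at most $R_*$ otherwise. Since $\E x\leqslant C\varepsilon^2$, Step 1 gives
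\[
\mathcal L_j\leqslant C\varepsilon^2j+R_*+C_\varepsilon D_0+C_\varepsilon\kappa^{-1}(1+\E J_j)\,.
\]
Insert \eqref{eq:J}, and take $\kappa$ so small that the resulting factor $C_\varepsilon\kappa^{p/2}$ is at most $\varepsilon^2\leqslant1/2$. Then $\limsup_j\mathcal L_j/j\leqslant C\varepsilon^2$. The durations of the steps are i.i.d., with mean at least $\varepsilon/2$. By Fatou's lemma, $\E(-\lambda_{\varepsilon,\kappa})\leqslant C\varepsilon$.

This holds for every initial condition. Hence the conditional expectation of $-\lambda_{\varepsilon,\kappa}$ given $(\xi_i,\tau_i)_{i\leqslant j}$ is also at most $C\varepsilon$. Letting $j\to\infty$, martingale convergence gives the almost sure lower bound.

\textbf{Step 4.} The kernel of $\Lambda^{-2d}$ is square integrable, and $\E[\rho(t_j)^{\otimes2}]=\mathcal M^j\rho_0^{\otimes2}$. Under Assumption~\ref{assu:E}, Proposition~\ref{prop:gap} therefore gives
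\[
\E\|\rho(t_j)\|_{H^{-d}}^2\leqslant C(1-c\varepsilon^2)^j\|\rho_0\|^2\,.
\]
By parabolic smoothing, $\|\rho(t_j+1)\|/\|\rho(t_j)\|_{H^{-d}}$ is bounded by a deterministic constant, which depends on $\kappa$ but not on $j$. Since $t_j/j\to\varepsilon$, the Borel--Cantelli lemma gives $\lambda_{\varepsilon,\kappa}\leqslant-c\varepsilon$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Generic vector fields}\label{sec:generic}

Let $\mathcal E$ be the space of real divergence-free fields on $\T^d$ which extend to entire functions, with the topology of uniform convergence on compact subsets of $\C^d$. Trigonometric polynomials are dense in $\mathcal E$, and $\mathcal E$ is dense among smooth divergence-free fields.

\begin{thm}\label{thm:generic}
For each $d\geqslant2$ there is $N_0(d)$, with $N_0(2)=12$, such that for $N\geqslant N_0(d)$, Assumptions~\ref{assu:H} and \ref{assu:E} hold on an open and dense subset of $\mathcal E^N$. In particular, \eqref{eq:goal} holds for all $F$ in this subset.
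\end{thm}

\begin{proof}
Both assumptions are open, by Cauchy's estimates. So it suffices to prove that each of them is dense.

\textbf{Step 1.} The matrices $v\otimes l$ with $l\in\Z^d$ and $v\perp l$ span $\mathfrak{sl}_d$. Hence there is a finite-dimensional space $\mathcal P\subset\mathcal E$ whose $1$-jets at every point span $\R^d\times\mathfrak{sl}_d$. Given $F$, consider the pairs $(x,G)\in\T^d\times\mathcal P^N$ such that $F+G$ violates Assumption~\ref{assu:E} at $x$. They form a finite union of submanifolds of codimension at least $N-(d^2+d-1)+1$. If $N\geqslant d^2+2d-1$, this exceeds $d$, so their projection to $\mathcal P^N$ has measure zero. Thus Assumption~\ref{assu:E} is dense.

\textbf{Step 2.} We choose finitely many pairs $(l_\alpha,v_\alpha)\in\Z^d\times\R^d$, with $v_\alpha\perp l_\alpha$ and $L=\max|l_\alpha|$, having the following property. For every unit vector $k$, after relabelling and changing the signs of some $l_\alpha$,
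\begin{equation}\label{eq:modes}
l_1\cdot k>\tfrac23L\,,\quad l_2\cdot k>\tfrac23L\,,\quad\omega:=(l_2\cdot v_1)(k\cdot v_2)-(l_1\cdot v_2)(k\cdot v_1)\neq0\,.
\end{equation}
In the plane, with $v_\alpha=l_\alpha^\perp$, we have $\omega=(l_2\cdot l_1^\perp)\,k\cdot(l_1+l_2)^\perp$. Among the twelve integer vectors of length $5$, at least three make an angle at most $\pi/4$ with $k$. Their three pairwise sums cannot all be parallel to $k$. So six pairs suffice when $d=2$.

In general, for each $k$ we can satisfy \eqref{eq:modes} with real unit vectors in a plane containing $k$, and $L=1$. The conditions are open, so finitely many choices cover the sphere. We then move the $l_\alpha$ to nearby rational vectors, adjust the $v_\alpha$, and clear denominators. By compactness, $|\omega|$ can be taken bounded below uniformly in $k$. Multiplying all the $l_\alpha$ by an integer preserves \eqref{eq:modes}, so $L$ can be taken arbitrarily large.

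\textbf{Step 3.} Let $Y_{2\alpha-1}=v_\alpha\cos(l_\alpha\cdot x)$ and $Y_{2\alpha}=v_\alpha\sin(l_\alpha\cdot x)$, completed by zero fields to an $N$-tuple. We estimate $q_a^Y$ for large $a$, with constants independent of $a$. Fix $|k|=1$. Changing the sign of $l_\alpha$ does not affect $q_a^Y$, so we may assume \eqref{eq:modes} and $\theta_\alpha:=a\,l_\alpha\cdot k/|k|\geqslant0$ for all $\alpha$. Put
\[
g_{\alpha\beta}=l_\alpha\cdot\na_k\theta_\beta=a\big(l_\alpha\cdot l_\beta-(l_\alpha\cdot k)(l_\beta\cdot k)\big)
\]
and
\[
w_\alpha=\im p_{2\alpha-1}+\ii\im p_{2\alpha}=\ii(k\cdot v_\alpha)\sinh(\theta_\alpha)\,e^{\ii l_\alpha\cdot x}\,.
\]
Using $l_\alpha\cdot v_\alpha=0$, direct differentiation gives
\begin{align*}
\sum_{i=2\alpha-1}^{2\alpha}\{\re p_i,\im p_i\}&=-(k\cdot v_\alpha)^2g_{\alpha\alpha}\cosh2\theta_\alpha\,,\\
H_\alpha:=\Omega_{2\alpha-1,2\alpha}&=\tfrac12(k\cdot v_\alpha)^2g_{\alpha\alpha}\sinh2\theta_\alpha\geqslant0\,,\\
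Z:=|\{w_1,w_2\}|&=\big|\omega\sinh\theta_1\sinh\theta_2+g_{12}(k\cdot v_1)(k\cdot v_2)\sinh(\theta_2-\theta_1)\big|\,.
\end{align*}
Note that $\{w_1,w_2\}=(\Omega_{13}-\Omega_{24})+\ii(\Omega_{14}+\Omega_{23})$.

For every orthogonal matrix $O$ we have $\|\Omega\|_1\geqslant\sum O_{ij}\Omega_{ij}$. Take $O$ block diagonal, equal to $e_{2\alpha-1}\wedge e_{2\alpha}$ on the blocks $\alpha\geqslant3$. On the first four indices, take a combination of
\[
e_1\wedge e_2+e_3\wedge e_4\,,\qquad e_1\wedge e_3-e_2\wedge e_4\,,\qquad e_1\wedge e_4+e_2\wedge e_3
\]
whose coefficients form a unit vector. It is orthogonal, because these three antisymmetric matrices anticommute and have square $-I$. Optimizing over the coefficients, with $H=H_1+H_2$, we get
\[
q_a^Y\geqslant2\big(\sqrt{H^2+Z^2}-H\big)-\sum_\alpha(k\cdot v_\alpha)^2g_{\alpha\alpha}e^{-2\theta_\alpha}\geqslant\frac{2Z^2}{2H+Z}-Ca\,.
\]
By \eqref{eq:modes}, for large $a$ we have $Z\geqslant ce^{\theta_1+\theta_2}$ and $2H+Z\leqslant Ca\,e^{2\max(\theta_1,\theta_2)}$. Therefore $q_a^Y\geqslant ca^{-1}e^{4La/3}$.

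\textbf{Step 4.} Let $G\in\mathcal E^N$ consist of trigonometric polynomials with wave numbers at most $L_0$. Take $L>3L_0$ and any $\delta\neq0$. On $|k|=1$, the first derivatives of the symbols $p_i$ are $O(ae^{L_0a})$ for $G$ and $O(ae^{La})$ for $Y$. By bilinearity of the bracket,
\[
q_a^{G+\delta Y}\geqslant c\delta^2a^{-1}e^{4La/3}-Ca^2e^{(L+L_0)a}\,,
\]
which is positive for large $a$. Since $\delta$ is arbitrary, Assumption~\ref{assu:H} is dense. This also proves the claim of Example~\ref{ex}.
\end{proof}

\subsection{The filamentation length}

The filamentation length of the scalar is $\ell(t)=\|\rho(t)\|/\|\na\rho(t)\|$. Take $F$ as in Theorem~\ref{thm:generic}, and $\varepsilon,\kappa,\rho_0$ as in Theorem~\ref{thm:main}. By \eqref{eq:lambda}, almost surely,
\[
c\sqrt{\frac\kappa\varepsilon}\ \leqslant\ \lim_{t\to\infty}\Big(\frac1t\int_0^t\ell(s)^{-2}\,\dd s\Big)^{-1/2}\ \leqslant\ C\sqrt{\frac\kappa\varepsilon}\,.
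\]
This is Batchelor's scale, with $\varepsilon$ as the effective strain rate of the rapidly modulated flow.

\begin{rem}
The proof needs a short correlation time, and bounded centred amplitudes with a density. It does not cover Navier--Stokes velocities. It also leaves open whether $\lambda_{\varepsilon,\kappa}$ converges as $\kappa\to0$.
\end{rem}

\section{Annex}

\subsection{Proof of Proposition~\ref{prop:calm}}

We use the standard calculus of the classes $\Psi^m$ of pseudodifferential operators on $\T^d$ \cite[Chapter 4]{RT}: products, adjoints, Sobolev bounds and G\aa rding's inequality. All the constants involve finitely many seminorms of the symbols. The commutator of operators with principal symbols $f$ and $g$ has principal symbol $-\ii\{f,g\}$.

Let $g$ be bounded and holomorphic on a tube of radius $a'>a$, so that $|\hat g_m|\leqslant e^{-a'|m|}\sup|g|$. Write $\av k=\sqrt{1+|k|^2}$. For $b$ near $a$, the operator $W_bgW_b^{-1}$ has symbol
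\[
\sum_{m\in\Z^d}\hat g_m\,e^{\ii m\cdot x}\,e^{-b(\av{k+m}-\av k)}\,.
\]
We have $|\av{k+m}-\av k|\leqslant|m|$. Moreover, $\av{k+m}-\av k-m\cdot k/\av k$ is a symbol of order $-1$ in $k$, with seminorms polynomially bounded in $m$. Hence $W_bgW_b^{-1}$ is in $\Psi^0$, with principal symbol $g(x+\ii bk/|k|)$. The seminorms of its symbol and of the remainder are $O(\sup|g|)$. Consequently, conjugation by $W_b$ maps differential operators of order $m$ with such coefficients boundedly into $\Psi^m$.

For a smooth $v\neq0$, write $\av S=\av{Sv,v}/\|v\|^2$ and $\Var S=\av{S^2}-\av S^2$. Suppose that $v'(t)=(S+K)v(t)$, with $S(t)$ symmetric and $K(t)$ antisymmetric. Then
\begin{equation}\label{eq:second}
(\ln\|v\|)'=\av S\,,\qquad(\ln\|v\|)''=2\Var S+\av{[S,K]}+\av{S'}\,.
\end{equation}
We shall often use that $|\av B|\leqslant C\av\Lambda$ for $B$ in a bounded subset of $\Psi^1$.

\begin{lem}\label{lem:melin}
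There is $c_0>0$ with the following property. Let $b$ be near $a$, let $\beta_1,\dots,\beta_N\in\R$ be small, and let the fields $G_i$ be holomorphic and uniformly close to $F_i$ on a fixed tube of radius $a'>a$. Let $S_i$ and $K_i$ be the symmetric and antisymmetric parts of $-W_b(G_i\cdot\na)W_b^{-1}+\beta_i\Lambda$. Then, for all smooth $v\neq0$,
\[
\sum_{i=1}^N\big(2\Var S_i+\av{[S_i,K_i]}\big)\geqslant c_0\av\Lambda-C\,.
\]
\end{lem}

\begin{proof}
The norm $\|\Omega\|_1$ is the maximum of $\sum o_{ij}\Omega_{ij}$ over real antisymmetric matrices $o$ of operator norm at most $1$. By Assumption~\ref{assu:H} and a partition of unity, there are $c_0,\eta>0$ and a smooth antisymmetric matrix $o(x,k)$, homogeneous of degree $0$ for $|k|\geqslant1$, such that $\|o\|\leqslant1-2\eta$ and
\begin{equation}\label{eq:symbol}
\sum_{i,j}o_{ij}\Omega_{ij}+\sum_i\{\re p_i,\im p_i\}\geqslant3c_0|k|\qquad(|k|\geqslant1)\,.
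\end{equation}
Quantize $o$, and compose with the projection on sufficiently high frequencies. This gives operators $O_{ij}=-O_{ji}\in\Psi^0$, with principal symbols $o_{ij}$, whose matrix has norm at most $1-\eta$ on $(L^2)^N$.

Let $\|v\|=1$, $\tilde S_i=S_i-\av{S_i}$ and $\Sigma=\sum_i\|\tilde S_iv\|^2=\sum_i\Var S_i$. The commutators $[\tilde S_i,O_{ij}]=[S_i,O_{ij}]$ are bounded. By antisymmetry,
\[
(1-\eta)\Sigma\geqslant\re\sum_{i,j}\av{\ii O_{ij}\tilde S_jv,\tilde S_iv}\geqslant\frac12\re\sum_{i,j}\av{O_{ij}\,\ii[S_i,S_j]}-C\sqrt\Sigma\,.
\]
It follows that
\[
2\Sigma+\sum_i\av{[S_i,K_i]}\geqslant\re\Big\langle\sum_{i,j}O_{ij}\,\ii[S_i,S_j]+\sum_i[S_i,K_i]\Big\rangle-C\,.
\]
When $b=a$, $\beta=0$ and $G=F$, the principal symbols of $S_i$ and $K_i$ are $\im p_i$ and $-\ii\re p_i$. The first-order operator on the right then has the principal symbol \eqref{eq:symbol}. For nearby parameters its principal symbol remains at least $2c_0|k|$, and G\aa rding's inequality concludes.
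\end{proof}

The stability of Lemma~\ref{lem:melin} under perturbation of the fields is what allows a positive correlation time.

\begin{lem}\label{lem:three}
There exist $\gamma,C_1,C_2>0$ such that the following hold for all $\psi\neq0$ in $L^2$, $b$ near $a$, and small $r>0$, $\beta\in\R$ and $z,z'\in\R^N$.
\begin{enumerate}
\item[(i)] If $\zeta$ is uniform on the sphere of radius $r$ in $\R^N$, then
\[\E V_{b+\gamma r^2}(U_\zeta\psi)\geqslant V_b(\psi)-Cr^2\,.\]
\item[(ii)] There is $e=e(b,\psi)\in\R^N$, with $|e|\leqslant Cn_b(\psi)$, such that
\[V_{b+\beta}(U_z\psi)\geqslant V_b(\psi)+e\cdot z-\big(\beta+C_1|z|(|z|+|\beta|)\big)n_b(\psi)\,.\]
In particular, $R_{b+\beta}(U_z\psi)\leqslant2R_b(\psi)$.
\item[(iii)] If $z$ and $z'$ are collinear, $h>0$ and $hR(\psi)$ is small, then
\[V_b\big(U_{z'-z}P(z,h)\psi\big)\geqslant V_{b+C_2hR(\psi)}(U_{z'}\psi)\,.\]
\end{enumerate}
\end{lem}

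\begin{proof}
For small $z$, the time-one flow of $F_z$ is holomorphic in $z$ and in $x$, on a fixed tube of radius larger than $a$. So the coefficients of $U_zX_iU_{-z}$, where $X_i=-F_i\cdot\na$, and those of $U_z\Delta U_{-z}$ are holomorphic and bounded on such a tube. The differentiations below are legitimate because $W_b$ is smoothing.

(i) By Duhamel's formula, $\partial_{z_i}U_z=X_i^zU_z$, where $X_i^z$ is the vector field
\[
X_i^z=\int_0^1U_{sz}X_iU_{-sz}\,\dd s=X_i+\tfrac12[X_z,X_i]+O(|z|^2)\,.
\]
Since $[X_i,X_i]=0$, we have $\partial_{z_i}X_i^z=O(|z|)$. Let $W=W_{b+\gamma|z|^2}$ and $v(z)=WU_z\psi$. Then $\partial_{z_i}v=B_iv$, with
\[
B_i=WX_i^zW^{-1}-2\gamma z_i\Lambda\,,\qquad\partial_{z_i}B_i=-2\gamma\Lambda+O(|z|)\quad\text{in }\Psi^1\,.
\]
By \eqref{eq:second} and Lemma~\ref{lem:melin},
\[
\Delta_z\ln\|v(z)\|\geqslant(c_0-2N\gamma-C|z|)\av\Lambda-C\,.
\]
With $\gamma=c_0/(4N)$ and $z$ small, this is at least $-C$. The mean value inequality gives (i).

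(ii) Let $m=C_1|z|(|z|+|\beta|)$, $b(t)=b+t\beta+mt(1-t)$ and $g(t)=V_{b(t)}(U_{tz}\psi)$ for $t\in[0,1]$. Apply \eqref{eq:second} with $S+K=W_{b(t)}X_zW_{b(t)}^{-1}-b'(t)\Lambda$, and drop the variance. This gives
\[
g''\geqslant\big(2m-C|z|(|z|+|\beta|+m)\big)\av\Lambda\,,
\]
which is non-negative if $C_1$ is large and $z$ is small. The claim is the inequality $g(1)\geqslant g(0)+g'(0)$, with $e_i=\re\av{W_bX_iW_b^{-1}}$ evaluated at $v=W_b\psi$. The last assertion follows from \eqref{eq:convex}.

(iii) For any $\phi$ and $v=W_b\phi$, splitting the spectrum of $\Lambda$ at $M=2R_b(\phi)/b$ gives
\[
\av{\Lambda^2}\leqslant Mn_b(\phi)+e^{2R_b(\phi)}\sup_{y\geqslant M}y^2e^{-2by}\leqslant CR_b(\phi)\,n_b(\phi)\,.
\]
Put $R=R(\psi)$, $\phi_t=U_{z'-tz}P(tz,th)\psi$, $b(t)=b+C_2hR(1-t)$ and $g(t)=V_{b(t)}(\phi_t)$. By collinearity, $\partial_t\phi_t=hU_{z'-tz}\Delta U_{tz-z'}\phi_t$. Since $\|\phi_t\|\leqslant\|\psi\|$, we get
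\[
g'\geqslant h\,n_{b(t)}(\phi_t)\big(C_2R-C(\ln\|\psi\|-g)\big)\,.
\]
By (ii), $\ln\|\psi\|-g(0)\leqslant2R$. With $C_2=3C$, the function $g$ is therefore non-decreasing on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:calm}]
The comparison of $\cR$ with $R(\psi)$ follows from Lemma~\ref{lem:three}(ii). Set $\mu=\gamma/9$ and $\Gamma=4(C_1+\mu)$. Choose $T\geqslant1$ with $\Gamma e^{-T}\leqslant\mu$, and set $\delta_*=\mu/(2C_2T)$.

Let $s$ and $\xi$ be the variables used in the step. Put $\chi=\1_{s>T}$ and $\theta=s\wedge T+\chi$. Since $\theta=\E[s\mid s\wedge T]$, it has mean $1$ and variance at most $1$. Apply Lemma~\ref{lem:three}(iii) with $z=\varepsilon(s\wedge T)\xi$, $z'=\varepsilon\theta\xi$ and $h=\kappa\varepsilon(s\wedge T)$. As $C_2hR(\psi)\leqslant\mu\varepsilon^2$, we obtain
\begin{equation}\label{eq:inviscid}
\cV'\geqslant V_{a+\varepsilon^2(\Gamma\chi+\mu)}(U_{\varepsilon\theta\xi}\psi)\,.
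\end{equation}
With Lemma~\ref{lem:three}(ii), this gives $x\leqslant C\varepsilon\mathfrak n$.

Suppose that the initial label is $*$. Condition on $s$ and $|\xi|$, and apply Lemma~\ref{lem:three}(i) and then \eqref{eq:convex} to \eqref{eq:inviscid}. Since $\E\theta^2\geqslant1$ and $\E|\xi|^2\geqslant1/3$,
\[
\E\cV'\geqslant\cV+\varepsilon^2\big(\gamma/3-\Gamma e^{-T}-\mu\big)\mathfrak n-C\varepsilon^2\geqslant\cV+\varepsilon^2(\mu\mathfrak n-C)\,.
\]
Suppose that the label is $\xi$. Apply Lemma~\ref{lem:three}(ii) to $U_{\varepsilon\xi}\psi$, with $b=a+\Gamma\varepsilon^2$, $z=\varepsilon(\theta-1)\xi$ and $\beta=\varepsilon^2(\mu-\Gamma(1-\chi))$. Here $\E z=0$ and $\E(1-\chi)\geqslant1/2$. For small $\varepsilon$, we get
\[
\E\cV'\geqslant\cV+\varepsilon^2\big(\Gamma/2-\mu-2C_1\big)\mathfrak n=\cV+\varepsilon^2\mu\mathfrak n\,.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:return}}

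In this subsection $\varepsilon$ is fixed, and $\kappa$ is small in terms of $\varepsilon$. Constants may depend on $\varepsilon$ and on parameters already chosen, but never on $\kappa$ or on the initial condition. Let $\Pi_y$ be the spectral projection on $\{\Lambda\leqslant y\}$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\|\Pi_y\psi\|\geqslant\tfrac12e^{V_b(\psi)}\qquad\text{whenever }y\geqslant2n_b(\psi)\,.
\end{equation}
The operator $P(z,h)$ is holomorphic in $z\in\C^N$ and in $h$, for $\re h>0$. The energy estimate gives
\begin{equation}\label{eq:complex}
\ln\|P(z,h)\|\leqslant C\,|\im z|^2/\re h\,.
\end{equation}
Recall that the logarithm of the norm of a holomorphic function is plurisubharmonic.

\begin{lem}\label{lem:green}
Let $\mathfrak m$ be a probability measure on $[-1,1]$ with bounded density. If $\varrho$ is large and $w\geqslant0$ is superharmonic on the disc $\{|t|<\varrho\}$, then
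\[
\int w\,\dd\mathfrak m\leqslant\Big(1+\frac C{\ln\varrho}\Big)w(y)\qquad\text{for all }y\in\C,\ |y|\leqslant1\,,
\]
where $C$ depends only on $\mathfrak m$.
\end{lem}

\begin{proof}
By the Riesz decomposition, it suffices to consider positive harmonic functions and the Green functions $G(\cdot,\zeta)$ of the disc. Harnack's inequality handles the former, and also the latter when $|\zeta|\geqslant\sqrt\varrho$. For $|\zeta|\leqslant\sqrt\varrho$ and $|t|\leqslant1$, we have $G(t,\zeta)=\ln(\varrho/|t-\zeta|)+O(1)$. Put $g=\ln(\varrho/(1+|\zeta|))\geqslant\frac12\ln\varrho-1$. Then $\int G(\cdot,\zeta)\,\dd\mathfrak m\leqslant g+C$ and $G(y,\zeta)\geqslant g-C$.
\end{proof}

The next lemma says that mass at low frequencies, once present, limits the decay.

\begin{lem}\label{lem:persist}
There are numbers $\varrho_i\geqslant1$, depending only on $N$, with the following property. Condition on $\tau_1,\dots,\tau_j$ and on the events $|\xi_i|\leqslant\alpha_i$, where $\alpha_i\in(0,1]$. Then, for every $y>0$,
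\[
\E\ln\frac{\|\rho_0\|}{\|\rho(t_j)\|}\leqslant2\ln\frac{\|\rho_0\|}{\|\Pi_y\rho_0\|}+2\kappa y^2t_j+\frac C\kappa\sum_{i=1}^j\tau_i\varrho_i^2\alpha_i^2\,.
\]
\end{lem}

\begin{proof}
Write $\xi_i=\alpha_is_i\omega_i$, with $\omega_i$ uniform on the sphere and $s_i$ of density $N|s|^{N-1}/2$ on $[-1,1]$. Choose $\varrho_i$ so that the factor in Lemma~\ref{lem:green} for this density is at most $1+2^{-i-1}$. The product of these factors is less than $2$.

Fix the $\omega_i$, and let $M$ be the last term in the statement. By \eqref{eq:complex}, the function $w=M+\ln(\|\rho_0\|/\|\rho(t_j)\|)$ is non-negative on the polydisc $\{|s_i|<\varrho_i\}$. It is superharmonic in each $s_i$. Applying Lemma~\ref{lem:green} to one variable at a time gives $\E w\leqslant2w(0)$. At $s=0$ we have $\rho(t_j)=e^{\kappa t_j\Delta}\rho_0$, whose norm is at least $e^{-\kappa y^2t_j}\|\Pi_y\rho_0\|$.
\end{proof}

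We now show that such mass is created within a bounded number of jumps.

\begin{lem}\label{lem:seed}
For each $\eta\in(0,1)$ there is an integer $m$, and then for each $\eta'>0$ there is $\Theta>0$, such that the following holds for small $\kappa$. If $r=\max(R_*,R(\rho_0))$, then with probability at least $1-\eta'$,
\begin{equation}\label{eq:seed}
\|\Pi_{\eta r}\,\rho(t_m)\|\geqslant e^{-\Theta\kappa r^2}\|\rho_0\|\,.
\end{equation}
\end{lem}

\begin{proof}
Take $\|\rho_0\|=1$. Note that $\kappa r\geqslant\delta_*\varepsilon$, so that $r$ is large.

\textbf{Step 1.} We first use very short steps with large amplitudes. Put $s_0=R_*/(4r)\leqslant1/4$ and $h=\kappa s_0$, so that $hr=\delta_*\varepsilon/4$. Fix a radius $r_1$ allowed in Lemma~\ref{lem:three}, and let $\gamma_1=\gamma r_1^2/2$. As $\varepsilon$ is small, $C_2hr\leqslant\gamma_1$. If $R(\phi)\leqslant r$, parts (i) and (iii) of that lemma provide a real $z$ with $|z|=r_1$ such that $\phi'=P(z,h)\phi$ satisfies
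\[
V_{a+\gamma_1}(\phi')\geqslant V_{a+2\gamma_1}(U_z\phi)\geqslant V_a(\phi)-C\,.
\]
If $n_{a+\gamma_1}(\phi')>\eta r/2$, then \eqref{eq:convex} gives $V_a(\phi')\geqslant V_a(\phi)+\gamma_1\eta r/4$. In that case $R(\phi')\leqslant r$, and we repeat the step.

Starting from $\rho_0$, the values of $V_a$ along these repetitions lie in $[-r,0]$. So within $m=\lfloor4/(\gamma_1\eta)\rfloor+1$ steps we reach a $\phi'$ with $n_{a+\gamma_1}(\phi')\leqslant\eta r/2$. By \eqref{eq:markov}, $\|\Pi_{\eta r}\phi'\|\geqslant e^{-r-C}$. We take $z=0$ in the remaining steps, which costs at most a factor $e^{-mhr^2}$. Define, for $z_i\in\C^N$ and $\re s_i>0$,
\[
w(z,s)=\frac1{\kappa r^2}\ln\big\|\Pi_{\eta r}P(z_m,\kappa s_m)\cdots P(z_1,\kappa s_1)\rho_0\big\|\,.
\]
We have found a real $z^*$, with $|z_i^*|\leqslant r_1$, such that
\[
w\big(z^*,(s_0,\dots,s_0)\big)\geqslant-C/(\kappa r)\geqslant-C's_0\,.
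\]

\textbf{Step 2.} The function $s\mapsto w(z^*,(s,\dots,s))$ is subharmonic on the right half-plane, and non-positive by \eqref{eq:complex}. Map this half-plane to the unit disc by $y=(1-s)/(1+s)$. Let $M(t)$ be the maximum on $|y|=t$, and let $y_0=(1-s_0)/(1+s_0)>1/2$. Since $M$ is non-positive and convex in $\ln t$,
\[
-C's_0\leqslant M(y_0)\leqslant\frac{\ln(1/y_0)}{\ln2}\,M(1/2)\leqslant2s_0M(1/2)\,.
\]
Thus $w\geqslant-C$ at some point of a fixed compact set.

By \eqref{eq:complex} and $\kappa r\geqslant\delta_*\varepsilon$, the plurisubharmonic functions $w$ are locally bounded above, uniformly in $\kappa$ and $\rho_0$. On a connected open set, such a family is bounded in $L^1_{\rm loc}$ unless it contains a sequence tending to $-\infty$ locally uniformly \cite[Theorem 3.2.12]{Hormander}. We have just excluded this. Hence every fixed polydisc contains a point where $w\geqslant-C$.

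Apply Lemma~\ref{lem:green} to $C-w$ in each variable, on a small polydisc centred at a real point. It shows that the functions $w$ are also bounded in $L^1_{\rm loc}\big((\R^N\times(0,\infty))^m\big)$. The random point $(\tau_i\xi_i,\tau_i)_{i\leqslant m}$ has a locally bounded density on this set. Restricting to a compact set of probability at least $1-\eta'/2$ and using Markov's inequality gives \eqref{eq:seed}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:return}]
Write $D_j=D(\rho(t_j))$. In the first three steps we assume $D_0<\infty$. With $r$ as in Lemma~\ref{lem:seed}, we have $\kappa r^2\leqslant2a^2D_0+C/\kappa$.

\textbf{Step 1.} We construct a bounded randomized stopping time $\iota\geqslant1$ such that
\begin{equation}\label{eq:drift}
\E D_\iota\leqslant\tfrac12D_0+C_3/\kappa\,.
\end{equation}
Choose $\eta$ with $64a^2\eta^2\leqslant1/8$. Let $m$ be given by Lemma~\ref{lem:seed}, and let $\mathcal G$ be the event \eqref{eq:seed}. By \eqref{eq:D} and the Cauchy--Schwarz inequality, we can choose $\eta'$ so that $\E[D_m\1_{\mathcal G^c}]\leqslant D_0/4$. Put $\iota=m$ on $\mathcal G^c$. On $\mathcal G$, let $\iota$ be independent and uniform on $\{m+1,\dots,m+j\}$.

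Apply \eqref{eq:sumD} and Lemma~\ref{lem:persist} from time $t_m$, with $y=\eta r$ and $\alpha_i=1$. This gives
\[
\E[D_\iota\1_{\mathcal G}]\leqslant\frac{CD_0}j+\Big(\frac{32\,\Theta}{\varepsilon j}+32\eta^2\Big)\kappa r^2+\frac{C(j)}\kappa\,.
\]
Taking $j$ large proves \eqref{eq:drift}.

\textbf{Step 2.} Suppose that $D_0\leqslant4C_3/\kappa$, so that $r\leqslant C_4R_*$. We show that $\nu$ is bounded by a fixed integer with probability at least some fixed $p_0>0$.

Apply Lemma~\ref{lem:seed} with $\eta'=1/2$ and a new $\eta$. On $\mathcal G$, require that for $1\leqslant i\leqslant j$,
\[
\tau_{m+i}\in[\varepsilon,2\varepsilon]\,,\qquad|\xi_{m+i}|\leqslant2^{-i}/\varrho_i\,.
\]
This has a positive probability independent of $\kappa$ and $\rho_0$. Conditionally on it, Lemma~\ref{lem:persist} bounds the mean decrease of $\ln\|\rho\|$ over $[t_m,t_{m+j}]$ by
\[
\big((2\Theta+4\eta^2\varepsilon j)C_4^2+C\big)\kappa R_*^2\,,
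\]
with $C$ independent of $j$. On the other hand, if $\nu>m+j$, then $D_{m+i}\geqslant\kappa R_*^2/(8a^2)$ for all $i\leqslant j$. The same decrease is then at least $\varepsilon j\kappa R_*^2/(64a^2)$. Choose $\eta$ small and then $j$ large, so that the first quantity is at most half the second. By Markov's inequality, $\nu\leqslant m+j$ with conditional probability at least $1/2$.

\textbf{Step 3.} Run the process in rounds. Use Step 1 when the current value of $D$ exceeds $4C_3/\kappa$, and the $m+j$ jumps of Step 2 otherwise. Stop after the round in which $\nu$ occurs. By \eqref{eq:D}, in each round the mean decrease of $\ln\|\rho\|$ and the mean final value of $D$ are at most $C$ times the initial value of $D$.

Consider the function equal to $D+M/\kappa$ before stopping, and to $0$ afterwards. If $M$ is large in terms of $p_0$, each round decreases its expectation by at least $D/4$. So the expected sum of the initial values of $D$ over all rounds is at most $4(D_0+M/\kappa)$. Since $D\geqslant\kappa$, the number of rounds is finite, and
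\[
\E\ln\frac{\|\rho_0\|}{\|\rho(t_\nu)\|}\leqslant C(D_0+\kappa^{-1})\,.
\]

\textbf{Step 4.} For a general $\rho_0$, let $R=R(\rho_0)$ and $B=\kappa R^2+\kappa^{-1}\geqslant R$. Use \eqref{eq:markov} with $y=2R/a$, and Lemma~\ref{lem:persist} with $j=2$. Given $\tau_1$ and $\tau_2$, the mean decrease of $\ln\|\rho\|$ up to time $t_2$ is at most $C(1+t_2)B$. By \eqref{eq:D}, this decrease is at least $c(t_2\wedge1)D_2$. Since $\E(1/t_2)<\infty$, we get $\E D_2\leqslant CB$. It remains to apply Step 3 from time $t_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gap}}

Deducing almost sure mixing from the two-point motion is a classical method \cite{DKK,BBPS}. The link between spectral gaps and the action on covectors appears, for instance, in \cite{DD}. In this subsection $U_z$ also denotes $U_z\otimes U_z$, acting on functions on $\T^{2d}$.

\begin{proof}
\textbf{Step 1.} We first prove that
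\begin{equation}\label{eq:gap0}
\int_{|z|\leqslant1}\|f-U_zf\|^2\,\dd z\geqslant c\|f\|^2\qquad\text{for }f\in L^2_0\otimes L^2_0\,.
\end{equation}
Otherwise there are unit vectors $f_n\rightharpoonup f$ with $\|f_n-U_zf_n\|\to0$ for almost every $z$ in the ball. The limit $f$ is invariant under all the $U_z$.

Suppose that $f\neq0$. It is the kernel of a compact operator commuting with the flows. So there is a non-zero finite-dimensional invariant subspace of $L^2_0$, with an orthonormal basis $(\phi_j)$. These functions are smooth, since the $F_i$ span $\R^d$ everywhere. The tensor $\sum_j\na\phi_j\otimes\na\phi_j$ is preserved by the flows. By Assumption~\ref{assu:E}, applied to the fields vanishing at a point, its value there is invariant under $SL_d(\R)$. It is therefore zero, and the $\phi_j$ are constant, a contradiction.

Suppose that $f=0$. Then a subsequence of $(f_n)$ has a microlocal defect measure \cite{Gerard}. This is a probability measure on the cosphere bundle of $\T^{2d}$, invariant under the lifted flows. One of the two components of the covector is non-zero on a set of positive measure. Restricting to this invariant set and projecting, we get a non-zero finite measure on $\T^d\times\mathbb S^{d-1}$ invariant under the lifts of all the $F_\xi$. These lifts span the tangent space by Assumption~\ref{assu:E}, so the measure has a smooth positive density. Now choose $\xi$ with $F_\xi(x)=0$ and $\na F_\xi(x)=\mathrm{diag}(1,-1,0,\dots,0)$. Its lift vanishes at $(x,e_1)$ and has non-zero divergence there. It cannot preserve such a density. This proves \eqref{eq:gap0}.

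\textbf{Step 2.} Fix $\xi$ and $\tau\leqslant1$, and let $f_t=P(t\xi,\kappa t)^{\otimes2}f$. This solves an advection-diffusion equation on $\T^{2d}$. Put
\[
\mathfrak d=\|f\|^2-\|f_\tau\|^2=2\kappa\int_0^\tau\|\na f_t\|^2\,\dd t\,.
\]
Since $\|\na f_\tau\|\leqslant C\|\na f_t\|$ for $t\leqslant\tau$, Duhamel's formula gives
\[
|\av{U_{\tau\xi}f-f_\tau,f_\tau}|=\kappa\Big|\int_0^\tau\av{\na f_t,\na U_{(t-\tau)\xi}f_\tau}\,\dd t\Big|\leqslant C\mathfrak d\,.
\]
Hence $\|U_{\tau\xi}f-f_\tau\|^2=\mathfrak d-2\av{U_{\tau\xi}f-f_\tau,f_\tau}\leqslant C\mathfrak d$, and
\[
2\av{f-f_\tau,f}=\|f-f_\tau\|^2+\mathfrak d\geqslant c\|f-U_{\tau\xi}f\|^2\,.
\]
Let $n=\lceil1/\varepsilon\rceil$. On the event $\tau_1\in[\varepsilon,2\varepsilon]$, the law of $n\tau_1\xi_1$ dominates a fixed multiple of $\pi$. Moreover $\|f-U_{nz}f\|\leqslant n\|f-U_zf\|$. With \eqref{eq:gap0}, this gives $\av{f-\mathcal Mf,f}\geqslant c\varepsilon^2\|f\|^2$.

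Finally, $\mathcal M$ is self-adjoint, by the symmetry $\xi\mapsto-\xi$. It is non-negative, because integrating over $\tau_1$ makes it an average of resolvents of dissipative operators. Therefore $\|\mathcal M\|\leqslant1-c\varepsilon^2$.
\end{proof}

\end{document}
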